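\documentclass[a4paper,reqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\mathbb Q_\ell}\newcommand{\bt}{\mathbf t}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\Sht}{Sht}\DeclareMathOperator{\Spec}{Spec}
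\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\val}{val}

\begin{document}
\title{Higher Arithmetic Transfer at Parahoric Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Arithmetic transfer identities express intersection numbers on Rapoport--Zink spaces as derivatives of orbital integrals. The basic examples concern $U(n-1)\times U(n)$: the Arithmetic Fundamental Lemma (AFL) of W.~Zhang \cite{Z1} and its variants with level structure \cite{RSZ}. In this article we prove such an identity over local function fields for every parahoric level of $U(n-1)$, for derivatives of every order and in every characteristic. The test function is explicit and there is no error term.

Over $p$-adic fields with $p$ odd, the AFL is a theorem \cite{Z2,MZ,ZZ}. Arithmetic transfer at \emph{maximal} parahoric level is due to Z.~Zhang \cite{ZZ}, and further cases are studied in \cite{LRZ}. We know of no earlier identity for general parahoric level, in either characteristic. Over function fields, Yun \cite{Y2} introduced the intersection problem with $r$ legs at hyperspecial level and announced a higher AFL for strongly regular semi-simple elements. To our knowledge his proof has not appeared. A proof of the function field AFL through close fields, by Bartling and Mihatsch, is announced in \cite{BI}. We use none of these results, and we make no claim about $p$-adic fields.

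We state the theorem now and give the full definitions in Section \ref{s:AT}. Let $F_0=\F_q(\!(\pi)\!)$. A parahoric level is described by a tuple $\bt$, the type of a self-dual lattice chain, and it determines a test function $\varphi_\bt$ on the Jacquet--Rallis symmetric space. For each $\mu\in\{\pm1\}^r$ there is an intersection number $\Int_{\bt,\mu}(g)$ on a space of local shtukas with $r$ legs. Put
\begin{equation}\label{eq:p}
w_i=\sum_{h\le i}\mu_h-\sum_{h>i}\mu_h,\qquad
p_\mu(x)=\prod_{i=1}^r\frac{x-\mu_iw_{i-1}}2,\qquad
D=-\frac2{\log q}\frac d{ds}.
\end{equation}

\begin{thm}\label{thm:main}
For every regular semi-simple $g$ and every matching $\gamma$, the normalized orbital integral \eqref{eq:norm} satisfies
\[
\Int_{\bt,\mu}(g)=p_\mu(D)\Orb^\natural(\gamma,\varphi_\bt,s)\big|_{s=0},\qquad
\sum_{\mu}\Int_{\bt,\mu}(g)=D^r\Orb^\natural(\gamma,\varphi_\bt,s)\big|_{s=0}.
\]
\end{thm}

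For $r=0$ this is an explicit transfer of parahoric characteristic functions. For $r=1$ it is the arithmetic transfer identity in its usual shape, see Corollary \ref{cor:01}. Iwahori level is included.

The article is organized as follows. Both sides of Theorem \ref{thm:main} will turn out to depend only on a finite complete intersection $B$ on a smooth surface. Section \ref{s:chains} studies chains of ideals in $\cO_B$ as $B$ varies. The main point is that they form a smooth variety whose map to the space of all $B$ is small onto its image.

In Section \ref{s:traces} we attach to $B$ a projective scheme of ``shtukas of ideals'' and a virtual degree $\deg_{\bt,\mu}(B)$. We also define a signed count $a_j(B)$ of rational chains of colength $j$. Our general result is the following, where $N$ is the length of $B$ and $t$ is the sum of the entries of $\bt$.

\begin{thm}\label{thm:deg}
Assume that $N'=N-t$ has the parity of $r$. Then
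\[
\deg_{\bt,\mu}(B)=\sum_j(-1)^ja_j(B)\,p_\mu(N'-2j),\qquad
\sum_\mu\deg_{\bt,\mu}(B)=\sum_j(-1)^ja_j(B)(N'-2j)^r.
\]
\end{thm}

Section \ref{s:AT} deduces Theorem \ref{thm:main}. The product of the two shtuka spaces is singular in general, so we intersect on its logarithmic version. This is the ordinary product at hyperspecial level, and it follows the small resolution of \cite{ZZ} at maximal parahoric level.

Several ideas are taken from earlier work. Smallness and perverse continuation were introduced into the Jacquet--Rallis comparison by Yun \cite{Y1}. Computing shtuka intersection numbers as traces of correspondences, and comparing these on the generic locus, is the method of \cite{YZ,FYZ}. Our spaces of chains are variants of the parabolic flag Hilbert schemes of \cite{CGM}. Expressing a virtual class through Fulton's canonical class is due to Siebert \cite{Si}.

\section{Chains of ideals on a surface}\label{s:chains}
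In this section we construct the spaces of chains and their Hecke correspondences. Let $k=\F_q\subset k'=\F_{q^2}\subset\F=\overline k$. Let $S$ be the product of $\mathbb A^1_k$ and the norm one torus of $k'/k$. Thus $S_{k'}=\Spec k'[\pi,T^{\pm1}]$, and Galois conjugation sends $T$ to $T^{-1}$. We call $V(\pi)\subset S$ \emph{the line}. Fix $m,t\ge0$. A \emph{type} is a tuple $\nu\in\Z_{\ge0}^m$ with sum $t$.

\begin{defn}
A \emph{chain} over a $k$-algebra $R$ is a sequence of ideals $I^0\subseteq\dots\subseteq I^m$ of $\cO(S_R)$ with $\pi I^m\subseteq I^0$ and all $\cO(S_R)/I^a$ finite locally free over $R$. It has type $\nu$ if $I^a/I^{a-1}$ has rank $\nu_a$. Its \emph{colength} is the rank of $\cO(S_R)/I^m$. We write $\Hilb^\nu_j$ for the scheme of chains of type $\nu$ and colength $j$.
\end{defn}

Let $\tilde S\to S$ be obtained by adjoining $\varpi$ with $\varpi^{m+1}=\pi$. Grade its coordinate ring by $\Z/(m+1)$, with $\varpi$ in degree $1$. Then $I\mapsto\bigoplus_aI^a\varpi^a$ identifies chains with homogeneous ideals having finite locally free quotient.

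\begin{lem}\label{lem:hilb}
The scheme $\Hilb^\nu_j$ is smooth of pure dimension $2j+t$. The chains supported at a given point of $S(\F)$ form a subset of dimension at most $j$, and at most $j-1$ if $t=0$ and $j\ge1$.
\end{lem}
\begin{proof}
We work over $\F$ and replace $\tilde S$ by the plane with coordinates $\varpi,T$. If $t=0$ we may take $m=0$. If $t>0$, a chain supported at one point is supported on the line. In both cases the given point may be moved to the origin.

Homogeneous ideals form the fixed scheme of the group scheme of $(m+1)$-th roots of unity on the smooth Hilbert scheme of the plane. This fixed scheme is smooth in every characteristic \cite[Proposition A.8.10]{CGP}. The tangent space of the Hilbert scheme at a monomial ideal has the two torus weights
\[
(\alpha+1,-\beta),\qquad(-\alpha,\beta+1)
\]
for each box of the Young diagram, where $\alpha$ is the arm in the $\varpi$-direction and $\beta$ is the leg \cite{ES,Ha}. A weight is tangent to the fixed scheme if its first entry is divisible by $m+1$. In a row of length $\rho$, this holds for $\lfloor\rho/(m+1)\rfloor$ weights of the first kind and $\lceil\rho/(m+1)\rceil$ of the second. These are the numbers of boxes of degree $m$ and of degree $0$ in the row. So the totals are $j$ and $j+t$.

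Let $\lambda\in\mathbb G_m$ act on the plane with weights $(1,w)$, where $w\gg0$. Every ideal tends to a monomial one as $\lambda\to0$, which gives the dimension $2j+t$. An ideal supported at the origin also has a limit as $\lambda\to\infty$. It therefore lies in a Bia{\l}ynicki-Birula cell whose dimension is the number of negative tangent weights. Only weights of the first kind with $\beta>0$ are negative, so there are at most $j$. For $m=0$ and $j\geq1$ there are at most $j-1$, because some box has $\beta=0$.
\end{proof}

Fix $N\ge t$ and put $N'=N-t$. Let $\cA$ be the open subscheme of the Hilbert scheme of $N$ points on $S$ that parametrizes local complete intersections $B$. Let $\cX^\nu_j$ be the scheme of pairs $(I,B)\in\Hilb_j^\nu\times\cA$ with $V(I^0)\subseteq B$. We regard $I$ as a chain in $\cO_B$. Put $\cX^\nu=\coprod_j\cX^\nu_j$. The projection $f\colon\cX^\nu\to\cA$ is projective.

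\begin{lem}\label{lem:smooth}
The map $\cX_j^\nu\to\Hilb_j^\nu$ is smooth of relative dimension $2(N-j-t)$. In particular, $\cX^\nu$ is smooth of pure dimension $2N-t$.
\end{lem}
\begin{proof}
Consider a square-zero extension of Artinian rings, a point $(I,B)$ over the quotient and a lift of $I$. Near each of its points, $B$ is defined by a regular sequence of two elements of $I^0$. Lifting these to the lift of $I^0$ gives a flat lift of $B$ as required. The relative tangent space is $\Hom(I_B/I_B^2,I^0/I_B)\cong(I^0/I_B)^2$.
\end{proof}

Since $B$ is Gorenstein, there is, locally on the base, a linear form $\lambda$ on $\cO_B$ such that $(x,y)\mapsto\lambda(xy)$ is perfect. The annihilator of an ideal is its orthogonal complement for this pairing. Hence
\[
\iota(I)^a=\Ann_{\cO_B}(I^{m-a})
\]
commutes with base change and defines an isomorphism $\iota\colon\cX^\nu_j\to\cX^{\nu'}_{N'-j}$ over $\cA$, where $\nu'$ is $\nu$ reversed. It is called \emph{linkage} and satisfies $\iota^2=\mathrm{id}$.

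Let $\cA^\circ\subseteq\cA$ be the reduced locally closed subscheme of those $B$ that are \'etale and have exactly $t$ geometric points on the line. It is smooth of dimension $2N-t$. Ordering the points on the line and those off it defines a torsor over $\cA^\circ$ under $\Gamma=\mathfrak S_t\times\mathfrak S_{N'}$. A chain in such a $B$ consists of an ordered partition of type $\nu$ of the points on the line, together with the subset $V(I^m)$ of the other $N'$ points. In particular, $f^{-1}(\cA^\circ)$ is open in $\cX^\nu$ and finite \'etale over $\cA^\circ$.

\begin{prop}\label{prop:small}
The part of $\cX^\nu\times_\cA\cX^\nu$ that does not lie over $\cA^\circ$ has dimension less than $2N-t$. Consequently, $Rf_*\Ql[2N-t]$ is the intermediate extension of its restriction to $\cA^\circ$.
\end{prop}
\begin{proof}
For a geometric point $(I,J,B)$ put $Z=V(I^0\cap J^0)$. We stratify the pairs $(I,J)$ by the number of points of $Z$ and by all local lengths. Let $z$ be a point of $Z$ of length $y$, and let $\alpha,\beta$ be the lengths of $I^m/I^0$ and $J^m/J^0$ at $z$. We claim that $z$ and the two chains localized at $z$ depend on at most
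\[
2y-(\alpha+\beta)/2
\]
parameters, and on strictly fewer if $y\ge2$. We apply Lemma \ref{lem:hilb} in three cases.

If $\alpha=\beta=0$, the count is at most $2+2(y-1)$. For $y\ge2$, equality would force both ideals to have colength $y$. They then coincide, and the count is at most $y+1<2y$.

If $\alpha>0=\beta$, then $z$ lies on the line and the count is at most $1+(y-\alpha)+(y-1)=2y-\alpha$. The case $\beta>0=\alpha$ is symmetric.

If $\alpha,\beta>0$, the count is at most $1+2y-\alpha-\beta$. It can reach the claimed bound only if $\alpha=\beta=1$ and $I^0=J^0$ has colength $y$ at $z$. Then $J$ is determined by the line $J^m/J^0$ in the socle of $\cO_{Z,z}$. For $y\ge2$ this socle has dimension at most $y-1$. So the count is at most $1+(y-1)+(y-2)<2y-1$, and the claim is proved.

The sums of $\alpha$ and of $\beta$ over all $z$ both equal $t$. By Lemma \ref{lem:smooth} for $m=0$, choosing $B\supseteq Z$ adds $2(N-\operatorname{length}Z)$ parameters. So the locus where $Z$ is not reduced has dimension less than $2N-t$.

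Next we show that $\cX^\nu\setminus f^{-1}(\cA^\circ)$ has dimension less than $2N-t$. By the above with $J=I$, we may discard the points where $V(I^0)$ is not reduced. By linkage, we may also discard those where $V(\Ann I^m)$ is not reduced. At the remaining points all local lengths of $B$ are at most $2$, so $\cO_B$ has finitely many ideals. Moreover $B$ has at least $t$ distinct points on the line. A point of $B$ of length $y$ depends on at most $y+1\le2y$ parameters, and on one fewer if it lies on the line. Hence such $B$ outside $\cA^\circ$ form a set of dimension less than $2N-t$.

Finally, consider the triples with $Z$ reduced. Adding the points of $Z\setminus V(I^0)$ to every $V(I^a)$ gives a chain of type $\nu$ in the same $B$. This map to $\cX^\nu$ has finite fibers, so the previous paragraph finishes the proof of the estimate. It shows that $f$ is a small map onto the closure of $\cA^\circ$. As $\cX^\nu$ is smooth, the last assertion follows.
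\end{proof}

\begin{defn}
A \emph{point module} over $R$ is a graded $\cO(\tilde S_R)$-module $G=\bigoplus_{a=0}^mG^a$ whose pieces are invertible $R$-modules and on which $\cO(S)$ acts through a single point of $S(R)$. Its \emph{dual} is given by $(G^*)^a=(G^{m-a})^{-1}$ with the transposed action. In the Grothendieck group of vector bundles we put
\[
\kappa(G)=\sum_{a\in\Z/(m+1)}[\Hom(G^{a-1},G^a)]-m.
\]
\end{defn}

Homomorphisms of graded modules are always of degree $0$.

\begin{lem}\label{lem:quot}
Let $X$ be an $\F$-scheme and $E$ a graded vector bundle on $\tilde S_\F\times X$. The scheme of point module quotients $E\to G$ is smooth over $X$, with relative tangent class $\kappa(G)+[\Hom(E,G)]$.
\end{lem}
\begin{proof}
It is a closed subscheme of a Quot scheme. After trivializing the $G^a$, a point module is given by the $m+1$ arbitrary scalars describing $\varpi$ and by the value of $T$. Since $E$ is locally a sum of shifts of $\cO$, the maps $E\to G$ form a vector bundle over this parameter space. Our scheme is the quotient of the open set of surjections by the free action of $\mathbb G_m^{m+1}$. Both assertions follow.
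\end{proof}

Let $\cH^+\subseteq\cX^\nu\times_\cA\cX^\nu$ be the closed subscheme of triples $(J,I,B)$ such that $J\subseteq I$ and $G=I/J$ is a point module. Let $\cH^-$ consist of those with $J\supseteq I$ and $J/I$ a point module, and there put $G=(J/I)^*$. In both cases $\mathrm{pr}_2$ denotes the projection to $(I,B)$.

\begin{prop}\label{prop:hecke}
The schemes $\cH^\pm$ are smooth of pure dimension $2N-t$. On every geometric fiber of $\cH^\pm\to\cA$,
\[
[T\cH^\pm]-\mathrm{pr}_2^*[T\cX^\nu]=\kappa(G)-[G^0].
\]
\end{prop}
\begin{proof}
Linkage exchanges $\cH^+$ and $\cH^-$, reverses the type and commutes with $\mathrm{pr}_2$. On a geometric fiber, the choice of $\lambda$ shows that it preserves $G$. So it suffices to treat $\cH^-$ over $\F$.

Put $X=(\Hilb^\nu_j)_\F$, and let $H\to X$ be the scheme of chains $J\supseteq I$ with $J/I$ a point module. Then $\cH^-$ is the pullback of $H$ along the smooth map of Lemma \ref{lem:smooth}. It is enough to show that $H$ is smooth with $[TH]-[TX]=\kappa(G)-[G^0]$.

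Let $Z\subset\tilde S\times X$ be the universal subscheme, and choose a graded locally free resolution
\[
0\to E_1\xrightarrow{\ \alpha\ }E_0\to\cO\to\cO_Z\to0.
\]
The cokernel of $\alpha^\vee$ is $\omega=\mathcal Ext^2(\cO_Z,\cO)$. The form $d\varpi\wedge dT$ has degree $1$, so duality identifies $\omega^a$ with the $\cO_X$-dual of $\cO_Z^{m-a}$. Thus $J\mapsto(J/I)^*$ identifies $H$ with the scheme of point module quotients of $\omega$. Inside the smooth scheme of point module quotients $v\colon E_1^\vee\to G$, it is the zero locus of the section $v\circ\alpha^\vee$ of $\Hom(E_0^\vee,G)$.

This section is transversal. Indeed, fix a closed point of $H$. By the Hilbert--Burch theorem, every graded perturbation $\alpha+\epsilon\beta$ presents a flat first order deformation of the homogeneous ideal. The derivative of the section in that direction is $v\circ\beta^\vee$. Every map $E_0^\vee\to G$ has this form, because $v$ is surjective and $E_0^\vee$ is projective. So $H$ is smooth, and Lemma \ref{lem:quot} gives
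\[
[TH]-[TX]=\kappa(G)+[\Hom(E_1^\vee,G)]-[\Hom(E_0^\vee,G)].
\]
The class of $\cO_Z$ vanishes, since $\cO_Z$ is the cokernel of the injective endomorphism $T\otimes1-1\otimes T$ of the graded coherent module $\cO_Z\otimes_\F\F[T^{\pm1}]$. Hence $[E_0]-[E_1]=[\cO]$. As $\Hom(\cO,G)=G^0$, the formula follows.
\end{proof}

\section{Virtual degrees and Frobenius traces}\label{s:traces}
We now define the quantities in Theorem \ref{thm:deg} and prove it. From here on $m=2u+1$, and we fix a symmetric type
\[
\bt=(t_u,\dots,t_1,t_0,t_1,\dots,t_u).
\]
For $\mathbf i=(i_1,\dots,i_u)$ with $0\le i_a\le2t_a$, put $|\mathbf i|=\sum i_a$ and
\[
\nu(\mathbf i)=(i_1,\,2t_1-i_1,\,\dots,\,i_u,\,2t_u-i_u,\,t_0).
\]
Let $B\in\cA(k)$. Write $a_j^\nu(B)$ for the number of $k$-rational chains in $\cO_B$ of type $\nu$ and colength $j$, and set
\[
a_j(B)=\sum_{\mathbf i}(-1)^{|\mathbf i|}a_j^{\nu(\mathbf i)}(B).
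\]

Put $\cX=\cX^\bt$, and let $\Fr$ be its $q$-Frobenius. Linkage is an involution of $\cX$. Recall that Fulton's canonical class of a closed subscheme $Y$ of a smooth scheme $P$ is $c_F(Y)=c(TP)\cap s(Y,P)$. It does not depend on $P$ \cite[Example 4.2.6]{Fu}.

\begin{defn}
Let $\Sht_\mu(B)$ be the projective scheme of sequences $(I_0,\dots,I_r)$ of chains of type $\bt$ in $\cO_B$ such that
\[
(I_{i-1},I_i,B)\in\cH^{\mu_i}\quad(1\le i\le r),\qquad I_r=\iota(\Fr I_0).
\]
Let $G_i$ be the point module of the $i$-th step. With $Y=\Sht_\mu(B)_\F$, we put
\[
T^{\mathrm{vir}}=\sum_{i=1}^r\big(\kappa(G_i)-[G_i^0]\big),\qquad
\deg_{\bt,\mu}(B)=\int_Yc(T^{\mathrm{vir}})^{-1}\cap c_F(Y).
\]
\end{defn}

If $B$ has length less than $t$, there are no chains and all these numbers are zero.

We need some identities between class functions on symmetric groups. Let $\rho_\nu$ be the permutation representation of $\mathfrak S_t$ on ordered partitions of type $\nu$, and let $\mathrm{rev}$ be the endomorphism of $\rho_\bt$ that reverses the order of the parts. Let $W=\Ql x\oplus\Ql y$. We identify the standard basis of $W^{\otimes N'}$ with the subsets of $\{1,\dots,N'\}$, by recording the positions of $y$. Let $W_j$ be the span of the subsets with $j$ elements. Let $E^+$ and $E^-$ be the operators that remove, respectively add, one element in all possible ways, and let $C$ take complements. Put $\theta_\mu=CE^{\mu_r}\cdots E^{\mu_1}$. For an endomorphism $\theta$ of a representation $\rho$, write $\ch(\rho,\theta)$ for the class function $\sigma\mapsto\Tr(\theta\sigma\mid\rho)$, and $\ch(\rho)=\ch(\rho,\mathrm{id})$.

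\begin{lem}\label{lem:char}
Assume that $N'\equiv r\bmod2$. Then
\begin{align}
\ch(\rho_\bt,\mathrm{rev})&=\sum_{\mathbf i}(-1)^{|\mathbf i|}\ch(\rho_{\nu(\mathbf i)}),\label{eq:c1}\\
\ch(W^{\otimes N'},\theta_\mu)&=\sum_j(-1)^jp_\mu(N'-2j)\ch(W_j),\label{eq:c2}\\
\sum_\mu\ch(W^{\otimes N'},\theta_\mu)&=\sum_j(-1)^j(N'-2j)^r\ch(W_j).\label{eq:c3}
\end{align}
\end{lem}
\begin{proof}
The left side of \eqref{eq:c1} counts the partitions that are reversed by $\sigma$. In such a partition, the union $U_a$ of the two opposite parts of size $t_a$ is $\sigma$-stable. Given $U_a$, the number of its subsets that $\sigma$ maps to their complement is
\[
\prod_{\text{cycles }c\subseteq U_a}\big(1+(-1)^{|c|}\big)=\sum_{U\subseteq U_a,\ \sigma U=U}(-1)^{|U|}.
\]
Multiplying over $a$ and summing over the choices of the $U_a$ gives \eqref{eq:c1}.

The matrix $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)\in\GL(W)$ commutes with $\mathfrak S_{N'}$. It conjugates $C$ and $E^++E^-$ to the operators that act on $W_j$ by $(-1)^j$ and by $N'-2j$. Since $\sum_\mu\theta_\mu=C(E^++E^-)^r$, this proves \eqref{eq:c3}.

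For \eqref{eq:c2} we first show that
\begin{equation}\label{eq:sym}
p_\mu(-d-2)=(-1)^rp_\mu(d),\qquad p_\mu(d)=0\ \text{ if }-1\le d<|w_r|\text{ and }d\equiv r\bmod2.
\end{equation}
The numbers $w_i$ form a walk from $-w_r$ to $w_r$ with steps $2\mu_i$. If $c_i$ is the midpoint of the $i$-th step, the $i$-th factor of $p_\mu(d)$ is $(d+1-\mu_ic_i)/2$. The steps with a given midpoint $c$ alternate in direction, and two opposite ones contribute $((d+1)^2-c^2)/4$. One step remains unpaired for each $c\equiv r+1\bmod 2$ with $|c|<|w_r|$. These values of $c$ are symmetric about $0$, and the unpaired steps all have the same direction. This gives \eqref{eq:sym}.

By Schur--Weyl duality, the irreducible constituents of $W^{\otimes N'}$ under $\mathfrak S_{N'}$ have characters $\ch(W_j)-\ch(W_{j-1})$ for $0\le j\le N'/2$. Their multiplicity spaces are $\operatorname{Sym}^dW\otimes\det^j$, where $d=N'-2j$. On the monomials $e_w=x^{(d+w)/2}y^{(d-w)/2}$ we have
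\[
E^\pm e_w=\tfrac12(d\mp w)\,e_{w\pm2},\qquad Ce_w=(-1)^je_{-w}.
\]
Only $w=w_0$ contributes to the trace of $\theta_\mu$, which therefore equals $(-1)^jp_\mu(d)$. By \eqref{eq:sym} this also holds if $d<|w_0|$. So the left side of \eqref{eq:c2} is
\[
\sum_{0\le j\le N'/2}(-1)^jp_\mu(N'-2j)\big(\ch(W_j)-\ch(W_{j-1})\big).
\]
We have $W_{j-1}\cong W_{N'-j+1}$. By \eqref{eq:sym}, the term involving $W_{j-1}$ is the term of index $N'-j+1$ on the right side of \eqref{eq:c2}. The only index not accounted for is $(N'+1)/2$ for odd $N'$, and its coefficient vanishes because $p_\mu(-1)=0$.
\end{proof}

We will use the following trace formula \cite[Proposition A.12]{YZ}. Let $f\colon X\to A$ be a proper map of $k$-schemes, with $X$ smooth and separated of pure dimension $d$. Let $Z\to X\times_AX$ be proper, and let $\xi$ be a $d$-dimensional cycle class on $Z$. As a cohomological correspondence, $\xi$ induces an endomorphism of $Rf_*\Ql$. The refined intersection of $\xi$ with the graph of Frobenius is a sum of zero-cycles indexed by $A(k)$. The degree of the summand at $a$ is the trace of $\xi$ composed with geometric Frobenius on the stalk of $Rf_*\Ql$ at $a$.

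\begin{proof}[Proof of Theorem \ref{thm:deg}]
Consider the smooth scheme $P=\cX\times\cH^{\mu_1}\times\dots\times\cH^{\mu_r}$. Write its points as $(I_0;(J_0,I_1),\dots,(J_{r-1},I_r))$, where each entry is a point of $\cX$. The conditions $J_i=I_i$ for $0\le i<r$ define a closed subscheme $Z$. Refined pullback of $[P]$ along these $r$ diagonals gives a class $\xi$ of dimension $2N-t$ on $Z$. We regard $Z$ as a correspondence over $\cA$ by means of $(I_0,\iota I_r)$. Its intersection with the graph of Frobenius is the disjoint union of the schemes $\Sht_\mu(B)$ for $B\in\cA(k)$.

The refined intersection is the pullback of $[P]$ along the product of the $r$ diagonals and the graph of $\iota\circ\Fr$. The normal bundle $\mathcal E$ of this regular embedding is the sum of the pullbacks of $T\cX$ by $I_0,\dots,I_r$. On $Y=\Sht_\mu(B)_\F$, Proposition \ref{prop:hecke} gives $[TP]-[\mathcal E]=T^{\mathrm{vir}}$. By \cite[Proposition 6.1]{Fu}, the summand at $B$ has degree
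\[
\int_Yc(\mathcal E)\cap s(Y,P)=\deg_{\bt,\mu}(B).
\]

It remains to compute the trace. A representation $\rho$ of $\Gamma$ gives a local system on $\cA^\circ$. Take its intermediate extension, shifted to lie in degree $0$ on $\cA^\circ$, and let $\tau(\ch\rho)$ be the trace of Frobenius on the stalk at $B$. This defines a linear form $\tau$ on class functions of $\Gamma$. If $\theta$ is an endomorphism of $\rho$, the isotypic decomposition shows that the trace of $\theta$ composed with Frobenius is $\tau(\ch(\rho,\theta))$.

The covering $\cX^\nu_j$ of $\cA^\circ$ corresponds to $\rho_\nu\boxtimes W_j$. Proposition \ref{prop:small} and the Grothendieck trace formula therefore give
\begin{equation}\label{eq:count}
a^\nu_j(B)=\tau\big(\ch(\rho_\nu)\boxtimes\ch(W_j)\big).
\end{equation}

Again by Proposition \ref{prop:small}, the endomorphism defined by $\xi$ is determined by its restriction to $\cA^\circ$. There, a Hecke step adds or removes one and the same point in all $V(I^a)$. That point is off the line, since the points on the line belong to $V(I^0)$ but not to $V(I^m)$. Both projections of $\cH^\pm$ are \'etale over this locus, so $\xi$ restricts to the fundamental class of $Z$. The endomorphism is thus $\mathrm{rev}\boxtimes\theta_\mu$. The opposite convention for correspondences would give the transpose, which has the same class function because every element of $\Gamma$ is conjugate to its inverse. We obtain
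\[
\deg_{\bt,\mu}(B)=\tau\big(\ch(\rho_\bt,\mathrm{rev})\boxtimes\ch(W^{\otimes N'},\theta_\mu)\big).
\]
Now apply Lemma \ref{lem:char} and \eqref{eq:count}.
\end{proof}

Equation \eqref{eq:count} does not use the parity assumption. Since $W_j\cong W_{N'-j}$, it also shows that
\begin{equation}\label{eq:fe}
a_j(B)=a_{N'-j}(B).
\end{equation}

\section{Application to arithmetic transfer}\label{s:AT}
Let $F_0=k(\!(\pi)\!)$ and $F=k'(\!(\pi)\!)$, and let $\eta(x)=(-1)^{\val x}$ on $F_0^\times$. Let $V$ be an $F/F_0$-hermitian space of dimension $n\ge2$, with form linear in the first variable. Fix $e\in V$ with $(e,e)=1$ and put $V^\flat=e^\perp$. We keep $\bt$ and $\mu$, and we assume throughout that
\begin{equation}\label{eq:parity}
t\le n-1,\qquad\val\det V\equiv t+r\bmod2.
\end{equation}
Without these conditions the space $\cN^\flat$ below is empty. Every parahoric subgroup of $U(V^\flat)$ is the stabilizer of a self-dual lattice chain of some type $\bt$. Hyperspecial level is $\bt=(0)$ and maximal parahoric level is $\bt=(t_0)$.

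(1) For an $\F$-algebra $R$ put $V_R=V\otimes_FR(\!(\pi)\!)$. Let $\sigma$ act on $R(\!(\pi)\!)$ by the $q$-th power map on coefficients, and extend the form by $(x\otimes a,y\otimes b)=a\sigma(b)(x,y)$. A \emph{lattice} is a finite projective $R[[\pi]]$-submodule $L\subset V_R$ with $L[1/\pi]=V_R$. Then
\[
\Phi(L)=\{x\in V_R\mid(x,L)\subseteq R[[\pi]]\}
\]
is a lattice, namely the dual of $\sigma^*L$. A \emph{lattice chain} of type $\bt$ is a sequence $L^0\subseteq\dots\subseteq L^m\subseteq\pi^{-1}L^0$ whose first $m$ successive quotients have the ranks given by $\bt$. We identify it with the graded $R[[\varpi]]$-module $\bigoplus L^a\varpi^a$. This module is locally graded free of rank $n$, as one sees by lifting a homogeneous basis modulo $\varpi$.

(2) Let $\cN(V)$ be the ind-scheme over $\F$ of sequences $(L_0,\dots,L_r)$ of lattice chains of type $\bt$ with the following properties. We require $L_r^a=\Phi(L_0^{m-a})$. If $\mu_i=1$, we require $L^a_{i-1}\subset L^a_i$ with quotient an invertible $R$-module for all $a$, and put $G_i=L_i/L_{i-1}$. If $\mu_i=-1$, we require the same with the inclusion reversed, and put $G_i=(L_{i-1}/L_i)^*$. On all pieces of $G_i$, the element $\pi=\varpi^{m+1}$ acts by the same nilpotent scalar $\zeta_i$, the $i$-th \emph{leg}. This is the Rapoport--Zink space of local hermitian shtukas with $r$ legs and level $\bt$, compare \cite{HV,Y2}. We write $\cN=\cN(V)$ and $\cN^\flat=\cN(V^\flat)$. Adding $R[[\pi]]e$ to every lattice defines a closed immersion $\delta\colon\cN^\flat\to\cN$ that preserves the $G_i$.

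(3) The \emph{logarithmic product} $\cM$ parametrizes points of $\cN^\flat\times\cN$ together with isomorphisms of graded $R[\varpi]$-modules
\[
\varepsilon_i\colon G_i^\flat\otimes(G_i^{\flat,0})^{-1}\xrightarrow{\ \sim\ }G_i\otimes(G_i^0)^{-1},\qquad1\le i\le r,
\]
that are the identity in degree $0$. It is affine and of finite type over $\cN^\flat\times\cN$, and $U(V)$ acts on it through the second factor. For $\bt=(0)$, it is the product of $\cN^\flat$ and $\cN$ over the legs. For $\bt=(t_0)$, that product has a local equation $x_0x_1=x_0'x_1'$ at each leg. Then $\cM$ is the open part $x_0'=\varepsilon x_0$, $x_1=\varepsilon x_1'$, with $\varepsilon$ invertible, of a small resolution as in \cite{ZZ}. Let $\Delta\subset\cM$ be the image of the section $x\mapsto(x,\delta x,\mathrm{id})$ of $\cM\to\cN^\flat$.

\begin{lem}\label{lem:RZ}
The ind-scheme $\cN^\flat$ is formally smooth of dimension $r(n-1)$, and $\cM\to\cN^\flat$ is formally smooth of relative dimension $r(n-1)$. Their completions along closed subschemes of finite type are noetherian formal schemes. The normal bundle $\mathcal E$ of $\Delta$ satisfies
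\[
[T\cN^\flat]-[\mathcal E]=\sum_{i=1}^r\big(\kappa(G_i)-[G_i^0]\big).
\]
\end{lem}
\begin{proof}
Let $J\subset R$ be a square-zero ideal. The Frobenius of $R$ factors through $R/J$, so $\Phi(L)$ depends only on $L$ modulo $J$. In lifting a point from $R/J$ to $R$, the chain $L_r$ is therefore prescribed. One then chooses $L_{r-1},\dots,L_0$ in turn, with no further condition.

Put $E_i=L_i$ if $\mu_i=1$, and let $E_i$ be the $R[[\varpi]]$-dual of $L_i$ if $\mu_i=-1$. Choosing $L_{i-1}$ amounts to choosing the quotient $E_i\to G_i$. We argue as in Lemma \ref{lem:quot}, omitting the coordinate $T$. This shows that $\cN^\flat$ is formally smooth, with
\[
[T\cN^\flat]=\sum_i\big(\kappa(G_i^\flat)+[\Hom(E_i^\flat,G_i^\flat)]-1\big).
\]
Over a given point of $\cN^\flat$, choosing $(L_{i-1},\varepsilon_i)$ amounts to choosing a surjection $E_i\to G_i^\flat$ up to a scalar. So $\cM\to\cN^\flat$ is formally smooth, with relative tangent class $\sum_i([\Hom(E_i,G_i)]-1)$. Along $\Delta$ we have $E_i=E_i^\flat\oplus R[[\varpi]]$, with the last generator in degree $0$. The dimensions and the formula follow.

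Let $Y\subset\cN$ be closed and of finite type. Consider the $R$-points that lie in $Y$ modulo an ideal $J$ with $J^{q^c}=0$, for fixed $c$. The lattice $\Phi^c(L_0^0)$ depends only on the reduction modulo $J$, so it lies between two fixed lattices. The legs are nilpotent of bounded order. Hence $L_0^0$ and $\Phi(L_0^0)=L_r^m$ differ by a bounded power of $\pi$, and $\Phi$ preserves such bounds. It follows that $L_0^0$, and then every $L_i^a$, lies between two fixed lattices. So all infinitesimal neighborhoods of $Y$ are schemes of finite type, and the completion is noetherian. The same argument applies to $\cN^\flat$, and the assertion for $\cM$ follows.
\end{proof}

(4) An element $g\in U(V)$ is \emph{regular semi-simple} if $e,ge,\dots,g^{n-1}e$ is a basis of $V$. Proposition \ref{prop:ident} will show that $\Delta\cap g\Delta$ is then a projective scheme. We define, on the completion of $\cM$ along it,
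\[
\Int_{\bt,\mu}(g)=\chi\big(\cO_\Delta\otimes^{\mathbb L}_{\cO_\cM}\cO_{g\Delta}\big),
\]
where $\chi$ is the Euler characteristic over $\F$.

(5) Let $S_n=\{\gamma\in\GL_n(F)\mid\gamma\bar\gamma=1\}$. We write $e$ also for the last basis vector of $F^n$, and $e^*$ for the last coordinate. An element $\gamma\in S_n$ \emph{matches} $g$ if they have the same characteristic polynomial and $e^*\gamma^ie=(g^ie,e)$ for all $i\in\Z$. The Jacquet--Rallis orbital integral is
\[
\Orb(\gamma,\varphi,s)=\int_{\GL_{n-1}(F_0)}\varphi(h^{-1}\gamma h)\,\eta(\det h)\,|\det h|^s\,dh,
\]
where $|\pi|=q^{-1}$. For each type $\nu$, fix a lattice chain $M_\nu$ of type $\nu$ in $F_0^{n-1}$ with $M_\nu^0=\cO_{F_0}^{n-1}$, and let $K_\nu\subset\GL_{n-1}(F_0)$ be its stabilizer. Let $1_\nu$ be the characteristic function of the set of $\gamma\in S_n$ that stabilize all lattices $(M^a_\nu\otimes\cO_F)\oplus\cO_Fe$. The test function is
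\[
\varphi_\bt=\sum_{\mathbf i}(-1)^{|\mathbf i|}\operatorname{vol}(K_{\nu(\mathbf i)})^{-1}\,1_{\nu(\mathbf i)}.
\]
Put $v=\val\det(e,\gamma e,\dots,\gamma^{n-1}e)$ and $N=\val\det(e^*\gamma^{i-j}e)_{0\le i,j<n}$. The normalized orbital integral is
\begin{equation}\label{eq:norm}
\Orb^\natural(\gamma,\varphi_\bt,s)=(-1)^v\,q^{(v-(N-t)/2)s}\Orb(\gamma,\varphi_\bt,s).
\end{equation}
All terms of Theorem \ref{thm:main} are now defined, and we turn to its proof.

(6) Call $g$ \emph{integral} if its characteristic polynomial has coefficients in $\cO_F$ and all $(g^ie,e)$ lie in $\cO_F$. Assume this. Since $\det g$ is a unit, the ring $\cO_F[g]$ is stable under the adjoint involution $\dagger$, which sends $g$ to $g^{-1}$. The lattice $\Lambda=\cO_F[g]e$ is contained in its dual $\Lambda^\vee$, with colength $N$.

The pairing $(a,x)\mapsto(ax,e)$ identifies $\Lambda^\vee$ with $\Hom_{\cO_F}(\cO_F[g],\cO_F)$. This module is free of rank one because $\cO_F[g]$ is monogenic. Choose a generator $e_0$ and write $e=\beta e_0$. Then $Q=\Lambda^\vee/\Lambda$ is free of rank one over
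\[
A=\cO_F[g]/(\beta).
\]
Sending $T$ to $g$ makes $\Spec A$ a finite subscheme of $S_{k'}$. It is a local complete intersection, cut out by $\beta$ and the characteristic polynomial. The ideal $(\beta)$ consists of the $a$ with $(a\Lambda^\vee,\Lambda^\vee)\subseteq\cO_F$, so it is stable under $\dagger$. Hence $\Spec A$ descends to a point $B\in\cA(k)$. As $N\equiv\val\det V$, condition \eqref{eq:parity} says that $N'\equiv r\bmod 2$.

\begin{prop}\label{prop:ident}
If $g$ is not integral, then $\Delta\cap g\Delta$ is empty. If $g$ is integral, there is an isomorphism $\Delta\cap g\Delta\cong\Sht_\mu(B)_\F$ that preserves the $G_i$.
\end{prop}
\begin{proof}
The intersection is the equalizer of two sections of $\cM\to\cN^\flat$. Its $R$-points are the points of $\cN(R)$ with the following two properties. First, each lattice $L=L_i^a$ satisfies
\begin{equation}\label{eq:cond}
e\in L,\qquad(L,e)\subseteq R[[\pi]],\qquad gL=L.
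\end{equation}
Second, $g$ acts on all graded pieces of $G_i$ by the same scalar. The latter expresses the equality of the $\varepsilon_i$. A lattice satisfying \eqref{eq:cond} over a field can exist only if $g$ is integral, which we now assume.

The lattices with \eqref{eq:cond} are the $g$-stable lattices between $\Lambda_R$ and $\Lambda^\vee_R$. By $L/\Lambda_R=I\cdot Q_R$, they correspond to the ideals $I$ of $A\otimes_{k'}R=\cO(B)\otimes_kR$ with locally free quotient. Lattice chains correspond to chains of ideals, and $e_0$ identifies the successive quotients. The second property says precisely that the $G_i$ are point modules.

It remains to identify $\Phi$. Extend $\dagger$ to $A\otimes_{k'}R$ as $\dagger\otimes\sigma$. On $\cO(B)\otimes_kR$ this is $1\otimes\sigma$, so $I^\dagger$ generates $\Fr I$. The form induces a pairing on $Q_R$ with values in $R(\!(\pi)\!)/R[[\pi]]$. Its left kernel is zero because $\Phi(\Lambda_R^\vee)=\Lambda_R$. We have
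\[
(ae_0,bce_0)=(ab^\dagger e_0,ce_0).
\]
Thus $ae_0$ is orthogonal to $I\cdot Q_R$ if and only if $aI^\dagger=0$. So $\Phi(L)$ corresponds to $\Ann(\Fr I)$, and the condition on $L_r$ becomes $I_r=\iota(\Fr I_0)$.
\end{proof}

The intersection can have positive dimension. The next lemma computes its Euler characteristic from the scheme structure and the virtual tangent class.

\begin{lem}\label{lem:chi}
Let $\mathfrak M$ be a noetherian formal scheme, formally smooth and formally of finite type over $\F$. Let $\mathfrak M_1,\mathfrak M_2$ be formally smooth closed formal subschemes of complementary pure dimensions whose intersection $Y$ is a projective scheme. Let $\mathcal E$ be the restriction to $Y$ of the normal bundle of $\mathfrak M_1$. Then
\[
\chi(\cO_{\mathfrak M_1}\otimes^{\mathbb L}\cO_{\mathfrak M_2})=\int_Yc\big([T\mathfrak M_2]-[\mathcal E]\big)^{-1}\cap c_F(Y).
\]
\end{lem}
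\begin{proof}
The normal cone $C$ of $Y$ in $\mathfrak M_2$ is a closed subcone of $\mathcal E$, of pure dimension equal to the rank of $\mathcal E$. Filter by the powers of the ideal of $\mathfrak M_1$. This gives a spectral sequence of coherent $\cO_Y$-modules from $\mathcal Tor^{\cO_{\mathcal E}}_*(\cO_Y,\cO_C)$ to $\mathcal Tor^{\cO_{\mathfrak M}}_*(\cO_{\mathfrak M_1},\cO_{\mathfrak M_2})$. Locally it is the spectral sequence of the filtered Koszul complex, which converges by Artin--Rees \cite[Chapter IV, A.3]{Se}. So the left side equals $\chi(Lz^*\cO_C)$, where $z$ is the zero section of $\mathcal E$.

The Riemann--Roch class of $\cO_C$ is $[C]$ plus terms of lower dimension, and $z^!$ kills those terms. By \cite[Theorem 18.3]{Fu},
\[
\chi(Lz^*\cO_C)=\int_Yz^![C]=\int_Yc(\mathcal E)\cap s(C).
\]

It remains to see that $c(T\mathfrak M_2)\cap s(C)=c_F(Y)$. Embed $Y$ in a smooth scheme $P$, and let $C'$ be the normal cone of $Y$ in $\mathfrak M_2\times P$. After completion along $Y$, both projections are formally smooth and hence locally products with a formal polydisc. They give exact sequences of cones
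\[
0\to TP|_Y\to C'\to C\to0,\qquad0\to T\mathfrak M_2|_Y\to C'\to C_YP\to0.
\]
As in \cite[Example 4.2.6]{Fu}, both classes therefore equal $c(T\mathfrak M_2)c(TP)\cap s(C')$.
\end{proof}

\begin{lem}\label{lem:orb}
Let $\gamma$ match $g$, with no assumption on parity. If $g$ is not integral, then $\Orb(\gamma,\varphi_\bt,s)=0$. If $g$ is integral, then
\[
\Orb^\natural(\gamma,\varphi_\bt,s)=\sum_j(-1)^ja_j(B)\,q^{(j-N'/2)s}.
\]
\end{lem}
\begin{proof}
The orbital integral of $\operatorname{vol}(K_\nu)^{-1}1_\nu$ is a sum over the chains $M$ of type $\nu$ of $\cO_F$-lattices in $F^n$ such that each $M^a$ is stable under $\gamma$ and under Galois conjugation, contains $e$, and satisfies $e^*(M^a)\subseteq\cO_F$. A chain with $M^0=h\cO_F^n$ has weight $(-q^{-s})^{\val\det h}$.

The map $g^ie\mapsto\gamma^ie$ identifies $V$ with $F^n$, the operator $g$ with $\gamma$, and the form $(\,\cdot\,,e)$ with $e^*$. So such chains exist only for integral $g$, and then they lie between $\Lambda$ and $\Lambda^\vee$. Since $\bar\gamma=\gamma^{-1}$, Galois conjugation becomes $ae\mapsto a^\dagger e$ for $a\in F[g]$. It preserves $\Lambda$ and $\Lambda^\vee$ and sends $I\cdot Q$ to $I^\dagger\cdot Q$. Hence the chains $M$ correspond to the $k$-rational chains of type $\nu$ in $\cO_B$.

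For a chain of colength $j$, the module $M^0/\Lambda$ has length $N'-j$. Thus $\val\det h=v-(N'-j)$. After the normalization \eqref{eq:norm}, its weight is $(-1)^{N'-j}q^{(N'/2-j)s}$. Sum over $\mathbf i$, replace $j$ by $N'-j$ and use \eqref{eq:fe}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $g$ is not integral or $N<t$, all terms vanish. Otherwise apply Lemma \ref{lem:chi} to $\Delta$ and $g\Delta$, both of which project isomorphically to $\cN^\flat$. By Lemma \ref{lem:RZ} and Proposition \ref{prop:ident}, we get
\[
\Int_{\bt,\mu}(g)=\deg_{\bt,\mu}(B).
\]
The operator $D$ multiplies $q^{(j-N'/2)s}$ by $N'-2j$. So both identities follow from Theorem \ref{thm:deg} and Lemma \ref{lem:orb}.
\end{proof}

(7) We finish with the cases of zero and one leg. If $\val\det V\equiv t\bmod2$, choose a self-dual lattice chain of type $\bt$ in $V^\flat$. Let $K^\flat\subset U(V^\flat)$ be its stabilizer, and let $K\subset U(V)$ be the stabilizer of its sum with $\cO_Fe$.

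\begin{cor}\label{cor:01}
Let $t\le n-1$, and let $\gamma$ match a regular semi-simple element $g\in U(V)$. If $\val\det V\equiv t\bmod 2$, then
\[
(-1)^v\Orb(\gamma,\varphi_\bt,0)=\operatorname{vol}(K^\flat)^{-1}\int_{U(V^\flat)}1_K(h^{-1}gh)\,dh.
\]
Otherwise $\Orb(\gamma,\varphi_\bt,0)=0$ and, for $r=1$ and either sign $\mu$,
\[
(-1)^v\frac d{ds}\Big|_{s=0}\Orb(\gamma,\varphi_\bt,s)=-\Int_{\bt,\mu}(g)\cdot\log q.
\]
\end{cor}
\begin{proof}
For $r=0$, the space $\cN^\flat$ is the discrete set $U(V^\flat)/K^\flat$ of self-dual chains of type $\bt$. The intersection number counts the chains whose image under $\delta$ is fixed by $g$, which gives the first identity. If $N'$ is odd, the vanishing follows from Lemma \ref{lem:orb} and \eqref{eq:fe}. The last identity is then Theorem \ref{thm:main} with $p_\mu(x)=(x+1)/2$.
\end{proof}

\begin{thebibliography}{CGM}
\bibitem[BI]{BI} S.~Bartling, K.~Ito, \emph{Close fields, affine Springer fibers and fundamental lemmas}, arXiv:2603.18574.
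\bibitem[CGM]{CGM} E.~Carlsson, E.~Gorsky, A.~Mellit, \emph{The $\mathbb A_{q,t}$ algebra and parabolic flag Hilbert schemes}, Math. Ann. 376 (2020).
\bibitem[CGP]{CGP} B.~Conrad, O.~Gabber, G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.
\bibitem[ES]{ES} G.~Ellingsrud, S.~A.~Str{\o}mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. 87 (1987).
\bibitem[FYZ]{FYZ} T.~Feng, Z.~Yun, W.~Zhang, \emph{Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. 235 (2024).
\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Ha]{Ha} M.~Haiman, \emph{$t,q$-Catalan numbers and the Hilbert scheme}, Discrete Math. 193 (1998).
\bibitem[HV]{HV} U.~Hartl, E.~Viehmann, \emph{The Newton stratification on deformations of local $G$-shtukas}, J. Reine Angew. Math. 656 (2011).
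\bibitem[LRZ]{LRZ} C.~Li, M.~Rapoport, W.~Zhang, \emph{Quasi-canonical AFL and arithmetic transfer conjectures at parahoric levels}, preprint, 2024.
\bibitem[MZ]{MZ} A.~Mihatsch, W.~Zhang, \emph{On the Arithmetic Fundamental Lemma conjecture over a general $p$-adic field}, J. Eur. Math. Soc. 26 (2024).
\bibitem[RSZ]{RSZ} M.~Rapoport, B.~Smithling, W.~Zhang, \emph{Regular formal moduli spaces and arithmetic transfer conjectures}, Math. Ann. 370 (2018).
\bibitem[Se]{Se} J.-P.~Serre, \emph{Local algebra}, Springer, 2000.
\bibitem[Si]{Si} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Vieweg, 2004.
\bibitem[Y1]{Y1} Z.~Yun, \emph{The fundamental lemma of Jacquet and Rallis}, Duke Math. J. 156 (2011).
\bibitem[Y2]{Y2} Z.~Yun, \emph{Hitchin type moduli stacks in automorphic representation theory}, Proc. ICM 2018, arXiv:1809.01811.
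\bibitem[YZ]{YZ} Z.~Yun, W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. 186 (2017).
\bibitem[Z1]{Z1} W.~Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. 188 (2012).
\bibitem[Z2]{Z2} W.~Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. 193 (2021).
\bibitem[ZZ]{ZZ} Z.~Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, Duke Math. J. 174 (2025).
\end{thebibliography}
\end{document}
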